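\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\concept}[1]{\textbf{#1}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\title{Sublinear Indexes in Data Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a table which can be built quickly in parallel does not have to be stored. Suppose that a table is computed from a database by a constant-round massively parallel algorithm with total memory $M$ and memory $M^{\epsilon/3}$ per machine. The machines may compute arbitrary functions, and their communication may depend on the data. We prove that there is an index of $O(M^{1-\delta})$ cells, for a constant $\delta>0$, such that any cell of the table is recovered by $O(M^\epsilon)$ non-adaptive probes to the index and the raw database.

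Consequently, for data structures built in this way, going from near-linear space to $n+o(n)$ cells costs only a factor $n^{o(1)}$, both in query time and in certificate size. In particular, a polynomial of degree less than $n$, over any finite field of polynomial size, can be evaluated at any point with $O(n^\epsilon)$ probes to its coefficients and to $O(n^{1-\delta})$ extra cells. The same method shows that every $n\times n$ Vandermonde or Cauchy matrix, over every field, drops to rank $O(n^{1-\delta})$ after $O(n^\epsilon)$ changes per row and column. Thus even the generic Vandermonde matrix is not rigid in the sense of Valiant.
\end{abstract}

\section{Introduction}

A static data structure encodes a database of $n$ words as a table of $s$ cells, and answers each query by reading $t$ of them. For explicit problems with polynomially many queries, the lower bounds we can prove on $t$ improve as the space is restricted.
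\begin{itemize}
\item Near-linear space: for $s=n\,\mathrm{polylog}\,n$, the direct-sum method of P\v{a}tra\c{s}cu and Thorup~\cite{PT} gives $t=\Omega(\log n/\log\log n)$.
\item Linear space: for $s=O(n)$, Larsen~\cite{Larsen} proved $t=\Omega(\log n)$ for polynomial evaluation. Wang and Yin~\cite{WY} reached this bound for approximate near neighbor search. Both bounds hold for \emph{certificates}, that is, for nondeterministic probes.
\item Sublinear redundancy: for $s=n+r$ with $r\ll n$, G\'al and Miltersen~\cite{GM} proved that polynomial evaluation requires $t\ge n/r$, up to logarithmic factors.
\end{itemize}

How much hardness can be obtained by restricting the space? The most favorable setting for a lower bound is the one where the database is stored verbatim, a small \emph{index} is added, and the probes are non-adaptive. A bound $t\ge n^{\Omega(1)}$ against indexes of size $o(n)$, for a problem with $O(n)$ queries, would already give superlinear lower bounds for circuits of logarithmic depth~\cite{Valiant,CK,DKKS}. For linear problems and linear indexes, this is the question of matrix rigidity.

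Polynomial evaluation is a natural candidate for such a bound~\cite{DKKS}. It becomes easy with $n^{1+\epsilon}$ cells, by the data structure of Kedlaya and Umans~\cite{KU}. However, their table is larger than the database, and a typical cell of it depends on all the coefficients. It is not apparent how a small index could be a substitute for such a table.

We show that it can, and that the reason has nothing to do with polynomials. The only property needed is that the table can be built in a few rounds of parallel computation. The models in the following statement are defined in Section~\ref{sec:model}.

\begin{theorem}[main theorem]\label{thm:main}
For every $0<\epsilon\le1$ there is a $c=\Omega(\epsilon^3/\log^2(2/\epsilon))$ such that the following holds. If a table is computed by a parallel algorithm with total memory $M$, local memory $M^{\epsilon/3}$ and $R$ rounds, where $1\le R\le\log M$, then it has an $(r,w,t)$-index with
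\[
r=O\bigl(R\cdot M^{1-c/R^2}\bigr)\qquad\text{and}\qquad t=O(R\cdot M^{\epsilon}).
\]
\end{theorem}

The point is that the exponent of $t$ does not depend on $R$. Recomputing a cell from the database takes up to $M^{(R+1)\epsilon/3}$ probes, which is useless once there are enough rounds for every output to depend on every input.

\subsection{Our contributions}
\begin{enumerate}
\item We prove an index lemma for networks that alternate arbitrary local computation with fixed exchanges of data (Section~\ref{sec:lemma}), and derive Theorem~\ref{thm:main} from it (Section~\ref{sec:parallel}).
\item We limit the separation between linear and near-linear space. A near-linear data structure with a constant-round construction can be replaced by an index of $O(n^{1-\delta})$ cells at the price of a factor $O(n^\epsilon)$ in time, and the same holds for certificates (Corollary~\ref{cor:space}). For polynomial evaluation we obtain an index of $O(n^{1-\delta})$ cells with $O(n^\epsilon)$ probes (Theorem~\ref{thm:poly}). This rules out the hoped-for lower bound. By~\cite{GM}, a polynomial saving in the index does require polynomially many probes.
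\item We prove that Vandermonde and Cauchy matrices are never rigid, whatever the nodes and the field (Theorem~\ref{thm:vandermonde}). This settles the case of algebraically independent nodes. For that case, Lokam~\cite{Lokam} proved that $\Omega(n^2)$ changes are needed to reach rank $c'\sqrt n$, for a small constant $c'$, and left the range of linear rank open.
\end{enumerate}

\begin{table}[t]
\centering\small
\begin{tabular}{|p{3.3cm}|p{5cm}|p{6.2cm}|}
\hline
object & proved here & closest earlier result\\
\hline
table built in $R=O(1)$ rounds & index $M^{1-\delta}$, time $M^\epsilon$ & time $M^{\Theta(\epsilon R)}$, by recomputation or by~\cite{Viola}\\
\hline
polynomial evaluation & space $n+n^{1-\delta}$, time $n^\epsilon$ & space $n^{1+\epsilon}$, time $\mathrm{polylog}\,n$~\cite{KU}\\
\hline
Vandermonde matrix, $n^\epsilon$ changes per row & rank $n^{1-\delta}$, for all nodes and all fields & rank $n/\exp((\log n)^{\Omega(1)})$, for nodes in geometric progression over $\mathbb C$~\cite{DL}\\
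\hline
\end{tabular}
\caption{Upper bounds in this paper, with constant factors omitted. Here $\epsilon>0$ is arbitrary, and $\delta>0$ depends on $\epsilon$ (and on $R$ in the first row).}
\end{table}

All our results are upper bounds in the cell-probe model or statements about rank. We do not raise the logarithmic lower bounds above, and the constants $\delta$ we obtain are small.

\subsection{Related work}
Valiant~\cite{Valiant} showed that a circuit of linear size and logarithmic depth yields an index of size $O(n/\log\log n)$ with $n^\epsilon$ probes. Viola~\cite{Viola} showed that a circuit of depth $d$ with $W$ wires and arbitrary gates yields an index of size $r$ with $(W/r)^d$ probes. Both arguments store some of the values that the circuit computes. This alone cannot prove Theorem~\ref{thm:main}: in a butterfly graph with $M$ inputs, deleting $o(M)$ vertices leaves almost all input--output pairs connected. Function inversion~\cite{FN} gives small adaptive indexes for problems based on sorting and searching~\cite{ACDI}. Recently, Alman and Vassilevska Williams~\cite{AV} gave a data structure for the entries of a thin matrix product that is polynomially smaller than the product.

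Alman and Williams~\cite{AW} proved that Walsh--Hadamard matrices are not rigid. This was extended to Fourier and circulant matrices~\cite{DL} and to Kronecker products~\cite{Alman,Kivva}. We use two ideas from these works. One is to set aside the indices of atypical Hamming weight~\cite{AW}. The other is to factor a Kronecker power into powers of triangular matrices~\cite{Alman,Kivva}. We apply them to the movement of data between machines, so the computation itself needs no algebraic structure.

The use of linear combinations to help move data goes back at least to Pudl\'ak, R\"odl and Sgall~\cite{PRS}. It also underlies coded caching~\cite{MN}, which motivated our approach. We further use the routing scheme of Valiant and Brebner~\cite{VB}.

\section{Indexes and parallel algorithms}\label{sec:model}
Logarithms are in base two, and $H$ is the binary entropy function. Let $\Sigma=\{0,1\}^w$ be the set of words. A data structure problem is a function $f:X\times Y\to Z$, where $X$ is the set of \concept{queries} and $Y\subseteq\Sigma^n$ is the set of \concept{databases}. A \concept{table} is a map $T:Y\to\Sigma^s$, and $T_y(i)$ denotes the $i$-th cell of $T(y)$.

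An $(s,w,t)$-cell-probing scheme computes $f(x,y)$ from $x$ by reading $t$ cells of $T(y)$. Following~\cite{WY}, the table gives \concept{$(s,w,t)$-certificates} if for every $x$ and $y$ there are $t$ cells such that $f(x,y')=f(x,y)$ whenever $T(y')$ agrees with $T(y)$ on these cells.

\begin{definition}
A problem $f$ has an \concept{$(r,w,t)$-index} if there is a map $I:Y\to\Sigma^r$ such that, for every query $x$, the value $f(x,y)$ is a function of at most $t$ cells of $(y,I(y))$ whose positions depend only on $x$. An index for a table $T$ is an index for the problem $(i,y)\mapsto T_y(i)$.
\end{definition}

Replacing each cell of a table by the cells that determine it gives the following.

\begin{proposition}\label{prop:compose}
Suppose that $T$ has an $(r,w,t)$-index. If $T$ is the table of an $(s,w,t_0)$-cell-probing scheme for $f$, then $f$ has an $(n+r,w,t_0t)$-cell-probing scheme. The same holds for certificates. If the original scheme is non-adaptive, then $f$ has an $(r,w,t_0t)$-index.
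\end{proposition}

\paragraph{Parallel algorithms.}
We use a non-uniform version of the massively parallel model~\cite{KSV,GSZ}. An algorithm with \concept{total memory} $M\ge n$ and \concept{local memory} $M^\gamma$ has $P=O(M^{1-\gamma})$ machines, each holding at most $B=O(M^\gamma)$ words. We assume $w=\Omega(\log M)$.

Initially each machine holds at most $B$ words of $y$, taken from fixed positions. A word may be given to several machines. In a \concept{round}, each machine applies an arbitrary function to its contents to produce at most $B$ \concept{packets}, each consisting of a word and a destination machine. Each machine must receive at most $B$ packets. These, ordered by sender and serial number, become its new contents. After the last round, each machine computes a fixed set of at most $B$ cells of $T(y)$, and these sets cover the table.

The machines may share a random string. In that case we require, for each $y$, that with probability at least $2/3$ the capacity bounds are respected and the whole table is correct. Sorting, prefix sums and batched searching take $O(1/\gamma)$ rounds in this model~\cite{GSZ}.

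Throughout, hidden constants may depend on $\epsilon$, on $\gamma$, and on the constants in the bounds for $P$ and $B$. We take $n$ and $M$ to be sufficiently large.

\section{The index lemma}\label{sec:lemma}
We first treat computations with one fixed pattern of communication. Fix integers $\ell,k\ge1$ and an abelian group $\Gamma$, and let $Q=2^\ell$ and $N=Q^k$.

A \concept{digit} is a subset of $[\ell]$, or equivalently a string of $\ell$ bits. A \concept{node} is a tuple $a=(a_1,\dots,a_k)$ of digits. The distance between two nodes is their Hamming distance as strings of $k\ell$ bits. We write $a^{j\leftarrow v}$ for $a$ with its $j$-th digit replaced by $v$. The $Q$ nodes $a^{j\leftarrow v}$ form the \concept{$j$-line} through $a$.

Each node $a$ has a \concept{port} for each digit $v$, holding an element $X[a,v]\in\Gamma$. The \concept{state} of $a$ is the vector $X[a,\cdot]\in\Gamma^Q$. There are two kinds of steps.
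\begin{itemize}
\item In a \concept{local step}, each node applies an arbitrary function to its own state. The function may depend on the node and on the step.
\item In an \concept{exchange} on digit $j$, the content of port $v$ of node $a$ moves to port $a_j$ of node $a^{j\leftarrow v}$. That is, $X'[a,v]=X[a^{j\leftarrow v},a_j]$.
\end{itemize}
An \concept{exchange network} of depth $D$ is a fixed sequence of local steps and $D$ exchanges.

\begin{lemma}[index lemma]\label{lem:index}
Consider an exchange network of depth $D$. Let $\theta>0$ satisfy $\beta:=6\theta D/k\le1/2$. Let $\mathcal B(a)$ be the set of nodes within distance $\beta k\ell$ of $a$, so that $|\mathcal B(a)|\le N^{H(\beta)}$. There is a list $I$ of at most $8DN\cdot Q^{-2\theta^2}$ elements of $\Gamma^Q$, computed from the initial states, such that the final state of each node $a$ is a function of
\begin{enumerate}
\item the initial states of the nodes in $\mathcal B(a)$, and
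\item at most $4DQ\,|\mathcal B(a)|$ entries of $I$, whose positions depend only on $a$, on $\theta$, and on the sequence of exchanged digits.
\end{enumerate}
If $\Gamma$ is a vector space and all local steps are linear, then $I$ and these functions are linear.
\end{lemma}

\noindent\textbf{Remark.}
After a single exchange, the state of a node already depends on its entire line. The lemma replaces this by a dependence on a small Hamming ball. When steps are composed, the radii of these balls add up, and local steps do not increase the radius at all.

\medskip
The proof rewrites an exchange as three steps, in each of which information travels in only one direction of the subset order. Two comparable sets of nearly equal size are close in Hamming distance, and almost all digits have size close to $\ell/2$.

\subsection{Exchanges as monotone steps}
For an array $x[u,v]\in\Gamma$ indexed by pairs of digits, define
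\begin{align*}
(Ux)[u,v]&=\sum_{J\subseteq u\setminus v}x[u\setminus J,\;v\cup J],\\
(Lx)[u,v]&=\sum_{J\subseteq v\setminus u}(-1)^{|J|}\,x[u\cup J,\;v\setminus J].
\end{align*}
Row $u$ of $Ux$ depends only on the rows $u'\subseteq u$ of $x$. Row $u$ of $Lx$ depends only on the rows $u'\supseteq u$.

\begin{lemma}\label{lem:shear}
For all digits $u,v$, we have $(ULUx)[u,v]=(-1)^{|v\setminus u|}\,x[v,u]$.
\end{lemma}
\begin{proof}
First let $\ell=1$, and write digits as bits. Both maps fix $x[0,0]$ and $x[1,1]$. Let $(p,q)=(x[1,0],x[0,1])$. The map $U$ adds $q$ to $p$, and the map $L$ subtracts $p$ from $q$. So $ULU$ is the familiar product of three shears:
\[
(p,q)\mapsto(p+q,\,q)\mapsto(p+q,\,-p)\mapsto(q,\,-p).
\]
This is the claimed identity.

For general $\ell$, regard $(u,v)$ as a sequence of $\ell$ pairs of bits. The integer matrices of $U$, of $L$, and of the signed transposition are then the $\ell$-th Kronecker powers of their matrices for $\ell=1$. The identity follows because Kronecker powers respect products.
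\end{proof}

\subsection{Proof of the index lemma}
Consider an exchange on digit $j$. On a $j$-line, the states form an array $x[u,v]=X[a^{j\leftarrow u},v]$, whose rows are the nodes of the line. The exchange transposes this array. By Lemma~\ref{lem:shear}, we may replace it by the three steps $U,L,U$, applied on every $j$-line, followed by a change of signs. The change of signs is a local step.

The new network computes the same final states. It consists of local steps and $3D$ \concept{monotone steps}. In a monotone step on digit $j$, the new state of $a$ depends only on the old states of the nodes $a'$ on its $j$-line for which $a'_j$ and $a_j$ are comparable under inclusion.

Call a node $a$ \concept{$j$-typical} if $\bigl||a_j|-\ell/2\bigr|\le\theta\ell$. By Hoeffding's inequality, the fraction of nodes that are not $j$-typical is at most
\[
2e^{-2\theta^2\ell}\le 2Q^{-2\theta^2}.
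\]
For each original exchange, say on digit $j$, the list $I$ records the states of all nodes that are not $j$-typical, at four moments: just before the first monotone step, and just after each of the three. Thus $I$ has at most $8DN Q^{-2\theta^2}$ entries.

\medskip
\textbf{Claim:} Let $\mathcal B_\tau(a)$ be the ball of radius $2\theta\ell\tau$ around $a$. At any moment when exactly $\tau$ monotone steps have been performed, the state of $a$ is a function of the initial states of the nodes in $\mathcal B_\tau(a)$ and of the following entries of $I$: for each exchange, say on digit $j$, the entries recorded for the $j$-lines that meet $\mathcal B_\tau(a)$.

\medskip
The claim holds at the start, and it is preserved by local steps. Consider the $\tau$-th monotone step, and let it be on digit $j$.

If $a$ is not $j$-typical, its new state is an entry of $I$. Suppose that $a$ is $j$-typical, and let $a'$ be a node on whose old state it depends. If $a'$ is not $j$-typical, that old state is an entry of $I$, recorded for the $j$-line through $a$. If $a'$ is $j$-typical, then since $a_j$ and $a_j'$ are comparable,
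\[
\mathrm{dist}(a,a')=\bigl||a_j|-|a'_j|\bigr|\le2\theta\ell .
\]
Hence $\mathcal B_{\tau-1}(a')\subseteq\mathcal B_\tau(a)$, and the induction hypothesis supplies the old state of $a'$. This proves the claim.

At the end $\tau=3D$, and the radius is $6\theta\ell D=\beta k\ell$. For each of the $D$ exchanges, at most $|\mathcal B(a)|$ lines meet $\mathcal B(a)$, and each line has at most $4Q$ recorded states. This gives the bound on the number of entries used. Finally, if the local steps are linear, then so is every map used above. \qed

\section{Indexes for parallel algorithms}\label{sec:parallel}
In a parallel algorithm, the destination of a packet depends on the data. The next lemma removes this dependence by the two-phase routing of~\cite{VB}.

\begin{lemma}\label{lem:route}
Let $0<\gamma\le1/3$ and $k=\lceil2/\gamma\rceil$. Suppose that $T$ is computed with total memory $M$, local memory $M^\gamma$ and $R\le\log M$ rounds. Then there is a distribution over exchange networks of depth $D=2kR$, differing only in their local steps, with the following properties.
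\begin{enumerate}
\item $N=O(M^{1-\gamma})$, $Q=\Omega(M^{\gamma/5})$ and $Q=O(M^{\gamma/2})$.
\item A state occupies $O(M^\gamma)$ words. An initial state consists of words of $y$ from fixed positions, padded with zeros.
\item For every $y$, with probability at least $1/2$, the final states contain all cells of $T(y)$ at fixed positions.
\end{enumerate}
\end{lemma}
\begin{proof}
By adding idle machines and unused capacity, assume that $P=\Theta(M^{1-\gamma})$ and $B=\Theta(M^\gamma)$. Let $\ell=\lceil(\log P)/k\rceil$. Then $P\le N\le2^kP$ and $Q=\Theta(M^{(1-\gamma)/k})$. Since $\gamma/5\le(1-\gamma)/k\le\gamma/2$, the first property holds. Assign the machines to distinct nodes.

A round is simulated by $2k$ exchanges, on the digits $1,\dots,k,1,\dots,k$. Each packet is given an independent, uniformly random intermediate node. It carries a header of $O(1)$ words, naming its sender, serial number, intermediate node and destination. The first $k$ exchanges move it to its intermediate node, one digit at a time, and the next $k$ move it to its destination. To change the $j$-th digit of a packet's position to $v$, the preceding local step places it in port $v$.

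We give each port room for $\lceil2B/Q\rceil$ packets, and let $\Gamma$ be the group of bit strings of the corresponding length under exclusive-or. Packets that do not fit are dropped. A state then occupies $O(B)$ words.

Fix $y$ and a random string on which the original algorithm succeeds. This fixes the senders and destinations of all packets. We bound the number of packets whose route uses port $v$ of node $a$ at an exchange on digit $j$.
\begin{itemize}
\item In the first phase, the sender must end with $(a_j,\dots,a_k)$, and the intermediate node must begin with $(a_1,\dots,a_{j-1},v)$. At most $BQ^{j-1}$ packets have such a sender, and each has such an intermediate node with probability $Q^{-j}$.
\item In the second phase, the destination must begin with $(a_1,\dots,a_{j-1},v)$, and the intermediate node must end with $(a_j,\dots,a_k)$. At most $BQ^{k-j}$ packets have such a destination, and each has such an intermediate node with probability $Q^{-(k-j+1)}$.
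\end{itemize}
In both cases the load is a sum of independent indicators with mean at most $B/Q=\Omega(M^{\gamma/2})$. By the Chernoff bound, it exceeds $2B/Q$ with probability at most $e^{-B/(3Q)}$. A union bound over the $DNQ$ choices of an exchange and a port shows that, with probability $1-o(1)$, no packet is dropped. The network then reproduces the algorithm. It therefore succeeds with probability at least $2/3-o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:route} with $\gamma=\epsilon/3$, and draw $nw+1$ independent networks. All of them fail on a given $y$ with probability at most $2^{-nw-1}$, and $|Y|\le2^{nw}$. So we can fix a list of $nw+1$ networks such that every database is handled correctly by one of them.

Choose $\beta\le1/2$ with $H(\beta)=\epsilon/2$, so that $\beta=\Omega(\epsilon/\log(2/\epsilon))$. Let $\theta=\beta/(12R)$. As $D=2kR$, we have $6\theta D/k=\beta$.

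The index of $y$ consists of the number of a network that is correct on $y$, and the list $I$ of Lemma~\ref{lem:index} for this network. The number takes $O(\log(nw))=O(w)$ bits, which is $O(1)$ cells. The list takes
\[
8DNQ^{-2\theta^2}\cdot O(M^\gamma)=O\bigl(R\cdot M^{1-2\theta^2\gamma/5}\bigr)=O\bigl(R\cdot M^{1-c/R^2}\bigr)
\]
cells, where $c=\beta^2\gamma/360$.

To recover a cell of $T(y)$, we compute the final state of the node that holds it. By Lemma~\ref{lem:index}, it suffices to read the number of the network and
\[
(1+4DQ)\,N^{H(\beta)}\cdot O(M^\gamma)=O\bigl(R\cdot M^{\gamma/2+\epsilon/2+\gamma}\bigr)=O(R\cdot M^\epsilon)
\]
cells of $y$ and $I$. The positions of these cells are the same for all networks in the list, so the probes are non-adaptive.
\end{proof}

\subsection{Applications}
\subsubsection{Linear versus near-linear space}
Call a family of tables \concept{parallelizable} if, for every constant $\gamma>0$, it is computed in a constant number of rounds with total memory $M=n^{1+o(1)}$ and local memory $M^\gamma$.

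\begin{corollary}\label{cor:space}
Suppose that $f$ has an $(s,w,t)$-cell-probing scheme with a parallelizable table. Then for every $\epsilon>0$ there is a $\delta>0$ such that $f$ has a scheme with $n+O(n^{1-\delta})$ cells and $O(tn^\epsilon)$ probes. It also has a scheme with $n+o(n)$ cells and $tn^{o(1)}$ probes. The same statements hold for certificates.
\end{corollary}
\begin{proof}
We may assume $\epsilon\le1$. Apply Theorem~\ref{thm:main} with $\epsilon/2$ in place of $\epsilon$, take $\delta=c/(2R^2)$, and use Proposition~\ref{prop:compose}. For the second statement, let $\epsilon$ tend to zero sufficiently slowly with $n$.
\end{proof}

\subsubsection{Polynomial evaluation}
Here the database consists of the coefficients $y_0,\dots,y_{n-1}\in\F_q$, one per cell. A query is a point $x\in\F_q$, and the answer is $\sum_iy_ix^i$. We assume $q=n^{O(1)}$ and $w=\Theta(\log n)$.

\begin{theorem}\label{thm:poly}
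For every $0<\epsilon\le1$ there is a $\delta>0$ such that polynomial evaluation has an $(O(n^{1-\delta}),w,O(n^\epsilon))$-index. In particular, it can be solved with $n+o(n)$ cells and $n^{o(1)}$ probes.
\end{theorem}
\begin{proof}
We describe a version of the table of Kedlaya and Umans~\cite{KU}. We then check that the number of rounds needed to build it stays fixed as its size approaches $n$.

Let $g=\lceil12/\epsilon\rceil$. Let $\delta_0=c/g^2$, where $c$ is the constant of Theorem~\ref{thm:main} for $\epsilon/4$. Fix a multiple $h$ of $g$ with $2/h\le\min\{\delta_0/2,\epsilon/4\}$, and let $b=\lceil n^{1/h}\rceil$. For $0\le i<n$, let $i_1,\dots,i_h$ be the digits of $i$ in base $b$, starting from the least significant.

\emph{Lifting to the integers.} Write $\F_q=\F_p(\xi)$ with $q=p^e$. For $\alpha=\sum_{j<e}\alpha_j\xi^j$ with $0\le\alpha_j<p$, let $\hat\alpha(Z)=\sum_{j<e}\alpha_jZ^j\in\Z[Z]$. Given a query $x$, put $x_j=x^{b^{j-1}}$ and
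\[
G(Z)=\sum_{i<n}\hat y_i(Z)\prod_{j=1}^h\hat x_j(Z)^{i_j}\in\Z[Z].
\]
The answer to the query is $G(\xi)$. The degree of $G$ is at most $e(hb+1)=O(b\log n)$. Its coefficients are nonnegative, and they are at most $G(1)\le n(ep)^{hb+1}=2^{O(b\log n)}$.

Let $\Lambda=b\lceil\log^2n\rceil$. For large $n$, we have $\deg G<\Lambda$ and $G(1)<2^\Lambda$. By the prime number theorem, the product of the primes in $(\Lambda,2\Lambda]$ exceeds $2^\Lambda$.

\emph{The table.} For every prime $\pi\in(\Lambda,2\Lambda]$, every $z\in\F_\pi$ and every $u\in\F_\pi^h$, let
\[
T_y[\pi,z,u]=\sum_{i<n}\hat y_i(z)\,u_1^{i_1}\cdots u_h^{i_h}\in\F_\pi .
\]
The table has at most $M:=(2\Lambda)^{h+2}=n^{1+2/h+o(1)}$ cells.

For each pair $(\pi,z)$, a query reads the cell with $u=(\hat x_1(z),\dots,\hat x_h(z))$, which contains $G(z)\bmod\pi$. Interpolation gives $G\bmod\pi$ for each $\pi$, and the Chinese remainder theorem gives $G$. This takes at most $2\Lambda^2=n^{2/h+o(1)}$ non-adaptive probes.

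\emph{Building the table.} For fixed $(\pi,z)$, arrange the values $\hat y_i(z)$ in an $h$-dimensional array of side $\pi$, padded with zeros. The cells $T_y[\pi,z,\cdot]$ are obtained by applying the $\pi\times\pi$ Vandermonde matrix of $\F_\pi$ along each axis.

Split the axes into $g$ groups of equal size, and treat one group in each stage. A stage acts independently on subarrays of at most $(2\Lambda)^{h/g}\le M^{\epsilon/12}$ cells. We pack these subarrays, for all pairs $(\pi,z)$, into $O(M^{1-\epsilon/12})$ machines. Each machine starts with the coefficients needed for its subarrays in the first stage, and one round redistributes the cells between consecutive stages. So the table is computed with total memory $M$, local memory $M^{\epsilon/12}$ and at most $g$ rounds.

By Theorem~\ref{thm:main}, the table has an index of $O(M^{1-\delta_0})$ cells with $O(M^{\epsilon/4})$ probes. Since $(1+\delta_0/2)(1-\delta_0)<1-\delta_0/2$, the index has $O(n^{1-\delta_0/2})$ cells. Since $M\le n^2$, Proposition~\ref{prop:compose} bounds the number of probes for a query by $n^{\epsilon/4+o(1)}\cdot O(n^{\epsilon/2})=O(n^\epsilon)$.

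The last statement follows by letting $\epsilon$ tend to zero slowly.
\end{proof}

\section{Non-rigidity implied by the index lemma}\label{sec:rigid}
Fix any field $\F$. We say that a matrix is \concept{$(r,t)$-decomposable} if it is the sum of two matrices over $\F$, one of rank at most $r$ and one with at most $t$ nonzero entries in each row and column.

Valiant's method~\cite{Valiant} requires $n\times n$ matrices whose rank cannot be reduced to $O(n/\log\log n)$ by changing $n^{1+\epsilon}$ entries, for some fixed $\epsilon>0$. Such matrices are called \concept{rigid}. A family is therefore not rigid if for every $\epsilon>0$ it is $(O(n^{1-\delta}),O(n^\epsilon))$-decomposable for some $\delta>0$.

\subsection{Products of block maps}
A \concept{$B$-block map} is a matrix that becomes block diagonal after its rows and columns are permuted, with at most $B$ rows and $B$ columns in each block. Blocks may be rectangular, and zero rows and columns are allowed.

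\begin{lemma}\label{lem:linear}
Let $0<\epsilon\le1$ and $R$ be constants, and let $c$ be as in Theorem~\ref{thm:main}. Let $A$ be a product of $R$ matrices, each an $O(M^{\epsilon/3})$-block map with at most $M$ rows and columns. Then $A$ is $(O(M^{1-c/R^2}),O(M^\epsilon))$-decomposable.
\end{lemma}
\begin{proof}
Let $\gamma=\epsilon/3$. Pack the blocks of each factor into $O(M^{1-\gamma})$ machines, each with $O(M^\gamma)$ inputs and outputs. Between consecutive factors, each coordinate is sent from the machine that produces it to the machine that uses it. This is a parallel algorithm with at most $R$ rounds, whose words are elements of $\F$ and whose communication is fixed.

In the proof of Lemma~\ref{lem:route}, we can therefore fix the intermediate nodes once so that no port overflows, and we can omit the headers. We obtain a single exchange network that computes $A$. In it, $\Gamma$ is a vector space over $\F$, all local steps are linear, and states have dimension $O(M^\gamma)$. Each input coordinate and each output coordinate belongs to exactly one node.

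Apply Lemma~\ref{lem:index} with $\beta$ and $\theta$ as in the proof of Theorem~\ref{thm:main}. It gives matrices $S$ and $W$ such that
\[
Ay=Sy+W\cdot I(y)\qquad\text{for all }y.
\]
Here $I$ is a linear map into a space of dimension $O(M^{1-c/R^2})$, which bounds the rank of $A-S$. An entry of $S$ is nonzero only if the nodes of its row and its column are within distance $\beta k\ell$. So each row and column of $S$ has $O(N^{H(\beta)}M^\gamma)=O(M^\epsilon)$ nonzero entries.
\end{proof}

\subsection{Vandermonde and Cauchy matrices}
The Vandermonde matrix with nodes $x_1,\dots,x_n\in\F$ is $V=(x_i^j)_{i\in[n],\,0\le j<n}$. A Cauchy matrix has the form $(1/(z_i-x_j))_{i,j\in[n]}$, where $z_i\ne x_j$ for all $i,j$.

\begin{theorem}\label{thm:vandermonde}
For every $0<\epsilon\le1$ there is a $\delta>0$ such that, over every field, every $n\times n$ Vandermonde matrix and every $n\times n$ Cauchy matrix is $(O(n^{1-\delta}),O(n^\epsilon))$-decomposable. The same holds for the inverse of a nonsingular Vandermonde matrix. All constants depend only on $\epsilon$.
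\end{theorem}

The classical algorithms for these matrices~\cite{BM} use a binary tree of polynomial products, which has logarithmic depth. We use a tree of constant depth and arity $b=n^{\Omega(1)}$. Forming the $b$ products at a vertex separately would multiply the memory by $b$, and this is more than Lemma~\ref{lem:linear} saves. The following lemma avoids the loss.

\begin{lemma}\label{lem:polymat}
Let $b\ge2$ and $d\ge0$ be integers, let $m=b^d$, and suppose that $|\F|\ge2b-1$. Let $1\le b'\le b$, and fix polynomials $C_1,\dots,C_{b'}\in\F[X]$ of degree less than $b'm$. Consider the linear map
\[
(F_1,\dots,F_{b'})\mapsto\sum_{a=1}^{b'}C_aF_a,\qquad\deg F_a<m,
\]
acting on coefficients. It is a product of $2d+2$ matrices, each a $\max\{2b,2^d\}$-block map with at most $2^{d+1}b'm$ rows and columns.
\end{lemma}
\begin{proof}
Write $C_a=\sum_{0\le j<b'}X^{jm}C_{ja}$ with $\deg C_{ja}<m$. The output is then
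\[
\sum_{j}X^{jm}W_j,\qquad\text{where }W_j=\sum_aC_{ja}F_a.
\]
By writing exponents in base $b$, regard each $F_a$ and each $C_{ja}$ as a polynomial in $X_1,\dots,X_d$ of individual degrees less than $b$. Here $X_i$ stands for $X^{b^{i-1}}$. Computed in these variables, each $W_j$ has individual degrees at most $2b-2$. Fix a set $E\subseteq\F$ of size $2b-1$, and perform the following steps.
\begin{enumerate}
\item Evaluate every $F_a$ on $E^d$, one variable at a time. This is a product of $d$ maps with blocks of size $(2b-1)\times b$.
\item At each point $u\in E^d$, multiply the vector $(F_a(u))_a$ by the fixed matrix $(C_{ja}(u))_{j,a}$. This is one map with blocks of size $b'\times b'$.
\item Interpolate every $W_j$, one variable at a time. This is a product of $d$ maps with blocks of size $(2b-1)\times(2b-1)$.
\item Add the coefficient of $X_1^{e_1}\cdots X_d^{e_d}$ in $W_j$ to the output coefficient with exponent $jm+\sum_ie_ib^{i-1}$.
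\end{enumerate}
In the last step, each input contributes to one output. Given the output exponent, $e_1$ is determined modulo $b$ and so has at most two values. Given $e_1$, the same holds for $e_2$, and so on. Finally $j$ is determined. Hence this step is a $2^d$-block map.

Every intermediate vector has at most $b'(2b)^d=2^db'm$ coordinates, and the output has at most $2b'm$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vandermonde}]
Let $h=\lceil3/\epsilon\rceil$ and $b=\lceil n^{1/h}\rceil$. If $|\F|<2b-1$, then a Vandermonde or Cauchy matrix has fewer than $2b$ distinct rows. Its rank is then $O(n^{1/3})$ and there is nothing to prove. So assume $|\F|\ge2b-1$.

Call a linear map \emph{simple} if it is a product of $O(h^2)$ matrices, each an $O(b)$-block map with $O(n)$ rows and columns. Since $b=O(n^{\epsilon/3})$, Lemma~\ref{lem:linear} shows that simple maps are decomposable as required. It remains to show that our matrices are simple.

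\emph{The numerator map.} For a set $J$ of indices and a vector $(y_i)$, define
\[
\Pi_J(X)=\prod_{i\in J}(1-x_iX),\qquad
F_J(X)=\sum_{i\in J}y_i\,\Pi_{J\setminus\{i\}}(X).
\]
We first show that $y\mapsto F_{[n]}$ is simple. Extend the index set to $[b^h]$ by setting $x_i=y_i=0$ for $i>n$. This changes neither polynomial, and $b^h=O(n)$.

Arrange the indices as the leaves of a complete $b$-ary tree of height $h$. If a vertex $J$ has children $J_1,\dots,J_b$, each with $m=b^d$ leaves, then
\[
F_J=\sum_{a=1}^b\Pi_{J\setminus J_a}\,F_{J_a}.
\]
Here $\deg F_{J_a}<m$, and $\Pi_{J\setminus J_a}$ is a fixed polynomial of degree less than $bm$. Apply Lemma~\ref{lem:polymat} with $b'=b$ to all vertices of one level simultaneously. A level is then a product of at most $2h$ block maps, each with at most $2^hb^h=O(n)$ rows and columns. There are $h$ levels, so the numerator map is simple.

\emph{Vandermonde matrices.} As formal power series,
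\[
\sum_{j\ge0}\Bigl(\sum_iy_ix_i^j\Bigr)X^j=\sum_i\frac{y_i}{1-x_iX}=F_{[n]}(X)\cdot\Pi_{[n]}(X)^{-1}.
\]
The inverse exists because $\Pi_{[n]}(0)=1$. So $V^{\mathsf T}y$ consists of the first $n$ coefficients of the product of $F_{[n]}$ with the fixed polynomial $\Pi_{[n]}^{-1}\bmod X^n$. By Lemma~\ref{lem:polymat} with $b'=1$ and $d=h$, the matrix $V^{\mathsf T}$ is simple. The transpose of a block map is a block map, so $V$ is simple too.

\emph{Cauchy matrices and inverses.} Reversing the $n$ coefficients of $F_{[n]}$ gives
\[
\tilde F(X)=\sum_jy_j\prod_{i\ne j}(X-x_i),
\]
so $y\mapsto\tilde F$ is simple. We have
\[
\sum_j\frac{y_j}{z_i-x_j}=\frac{\tilde F(z_i)}{\prod_j(z_i-x_j)}.
\]
Thus a Cauchy matrix is the map $y\mapsto\tilde F$, followed by the Vandermonde matrix with nodes $z_i$, followed by a diagonal matrix. It is therefore simple.

If the $x_j$ are distinct, Lagrange's formula shows that $V^{-1}$ is the diagonal matrix with entries $1/\prod_{i\ne j}(x_j-x_i)$, followed by the map $y\mapsto\tilde F$. So $V^{-1}$ is simple as well.
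\end{proof}

\end{document}
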